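\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\TExt}{\mathsf{TExt}}
\newcommand{\nmExt}{\mathsf{nmExt}}
\newcommand{\snm}{\mathsf{snmExt}}
\newcommand{\Cond}{\mathsf{Cond}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\acb}{\mathsf{AdvCB}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\PP}{\mathsf{PP}}

\title{Two Source Extractors with Negligible Error\\ for Polylogarithmic Entropy}
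\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Explicit two source extractors are known for min-entropy $O(\log n)$, but with constant error and one output bit (Li, 2023). For negligible error, the best construction needs min-entropy $n^{1-c}$ for a constant $c>0$ (Doron and Goodman, 2026). We reduce low error extraction to a communication lower bound for inner product, and obtain the following constructions. All of them run in time $\poly(n)$, however small the error is.
\begin{itemize}
\item For every error $\eps$, a two source extractor for min-entropy $k\ge\log^C(n/\eps)$ that outputs $2k-\log^C(n/\eps)$ bits.
\item A two source non-malleable extractor for min-entropy $k\ge\log^Cn$, with error $2^{-k^{\Omega(1)}}$ and output length $k^{\Omega(1)}$.
\item For every constant $\delta>0$, a two source extractor for min-entropy $n^{1/2+\delta}$ with error $2^{-n^{\Omega(1)}}$.
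\end{itemize}
The first two use, as a black box, the recent theorem that inner product is hard for randomized $\PP$ protocols. The third does not use that theorem.
\end{abstract}

\section{Introduction}

The subject of this paper is the error of explicit two source extractors. We review this problem and two related topics before stating our results.

\paragraph{Two source extractors.} An \emph{$(n,k)$ source} is a random variable on $\zo^n$ with min-entropy at least $k$, that is, no value has probability above $2^{-k}$. We write $U_m$ for the uniform distribution on $\zo^m$, and $\approx_\eps$ for statistical distance at most $\eps$.

\begin{definition}
A function $\TExt:\zo^n\times\zo^n\to\zo^m$ is a \emph{two source extractor} for min-entropy $k$ with error $\eps$ if $\TExt(X,Y)\approx_\eps U_m$ whenever $X,Y$ are independent $(n,k)$ sources. It is \emph{explicit} if it can be computed in time $\poly(n)$.
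\end{definition}

A random function works for $k=O(\log(n/\eps))$. Explicit constructions have followed two separate lines. The first aims at small entropy. Chattopadhyay and Zuckerman \cite{CZ} reached $k=\log^{O(1)}n$ with error $n^{-\Omega(1)}$, and after many refinements Li \cite{Li23} reached $k=O(\log n)$ with constant error and one output bit. These constructions end with a resilient function, and the running time needed for error $\eps$ is at least polynomial in $1/\eps$. So they cannot give the negligible error $n^{-\omega(1)}$ that cryptography requires. Improving the error and the output length is the first open problem listed in \cite{Li23}.

The second line aims at small error. Chor and Goldreich \cite{CG88} handled entropy rate above $1/2$, and Bourgain \cite{Bou} and Lewko \cite{Lew} went below $1/2$. Very recently, Li \cite{Li26} obtained error $2^{-\Omega(n)}$ for every constant rate. Doron and Goodman \cite{DG} obtained error $2^{-n^{\Omega(1)}}$ for $k=O(n^{1-c})$, where $c>0$ is an unspecified constant. Both works go through approximate duality. For polylogarithmic entropy, negligible error was known for \emph{condensers}, whose output only has to have high min-entropy \cite{BCDT}.

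\paragraph{Non-malleable extractors.} The following strengthening is due to Cheraghchi and Guruswami \cite{CG14}. It is the central object of \cite{Li23}.

\begin{definition}
A function $\nmExt:\zo^n\times\zo^n\to\zo^m$ is a \emph{two source non-malleable extractor} for min-entropy $k$ with error $\eps$ if, for all independent $(n,k)$ sources $X,Y$ and all $f,g:\zo^n\to\zo^n$ at least one of which has no fixed point,
\[(\nmExt(X,Y),\nmExt(f(X),g(Y)))\approx_\eps(U_m,\nmExt(f(X),g(Y))).\]
\end{definition}

The low error construction of \cite{Li23} needs rate above $2/3$ in one source. Li \cite{Li26} lowered the requirement to $O(n/\log n)$ in both. Li and Zhong \cite{LZ} handle polylogarithmic entropy, with polynomially small error.

\paragraph{Communication lower bounds.} Whether inner product lies in the communication polynomial hierarchy of Babai, Frankl and Simon \cite{BFS} was open for decades. A December 2026 preprint \cite{PH} shows that it does not. A second one \cite{PP} shows that inner product is hard even for randomized $\PP$ protocols. We show that the latter bound is enough to turn a suitable condenser into an extractor.

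\subsection{Our Results}

\paragraph{Two source extractors.} Our main theorem covers all errors and extracts almost all of the entropy.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $n\ge2$, $0<\eps\le1/2$ and integers $k$ with $\log^C(n/\eps)\le k\le n$, there is an explicit two source extractor for min-entropy $k$ with error $\eps$ and output length at least $2k-\log^C(n/\eps)$. Moreover, the first half of the output is $\eps$-close to uniform given $Y$, and the second half is $\eps$-close to uniform given $X$.
\end{theorem}

Thus for $k\ge\log^{C'}n$, with $C'$ a large enough constant, we get error $2^{-k^{\Omega(1)}}$ and $2k-o(k)$ output bits. The entropy requirement is polynomial in the optimal one, $O(\log(n/\eps))$. We do not reach that optimum, and for constant error the bound of \cite{Li23} remains better.

\paragraph{Non-malleable extractors.} The same method handles tampering.

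\begin{theorem}\label{thm:nm}
There is a constant $C$ such that for all $n\ge4$ and all integers $\ell\ge\log n$ with $\ell^C\le n$, there is an explicit two source non-malleable extractor for min-entropy $\ell^C$ with output length $\ell$ and error $2^{-\ell}$.
\end{theorem}

\paragraph{A construction from classical tools.} Theorems~\ref{thm:main} and~\ref{thm:nm} depend on the lower bound of \cite{PP}, stated below as Theorem~\ref{thm:pp}. That work is a recent preprint, and we use it without re-deriving its proof. The next theorem is independent of it, and already improves the entropy bounds of \cite{DG,Li26} for negligible error.

\begin{theorem}\label{thm:sqrt}
For every constant $\delta>0$ there is a constant $C$ such that Theorem~\ref{thm:main} holds with both occurrences of $\log^C(n/\eps)$ replaced by $n^{1/2+\delta}\log^C(n/\eps)$. The proof does not use Theorem~\ref{thm:pp}.
\end{theorem}

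\subsection{Overview of the Techniques}

\paragraph{A seed computed from the sources.} With an independent short seed $z$ the problem is easy: apply a strong seeded extractor to each source, and output the inner product of $\Ext(X,z)$ and $\Ext(Y,z)$. We do exactly this, with the seed $Z=\Cond(X,Y)$ produced by a two source condenser. Since $Z$ has nearly full entropy, it is a good seed for both sources except with negligible probability.

The difficulty is that conditioning on $Z=z$ makes $X$ and $Y$ dependent. The bias of the output is
\[\sum_z\E\Big[\one[\Cond(X,Y)=z]\cdot(-1)^{\ip{\Ext(X,z)}{\Ext(Y,z)}}\Big].\]
Each term is the correlation of inner product with the event $\Cond=z$. We make the extracted strings much longer than $z$, and we make this event simple as a communication problem. A correlation bound then controls every term.

\paragraph{Electing the seed.} Following \cite{CZ} and Ben-Aroya, Doron and Ta-Shma \cite{BDT}, we use a seeded non-malleable extractor to simulate $\poly(n)$ players. All but a few are honest, and the honest ones are almost $t$-wise independent. Each player's string can be computed with little communication.

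The players hold several elections. Every candidate has its own jury, each juror casts a veto with small probability, and the first candidate without a veto wins. This is the tribes function \cite{BL} on biased bits (see also \cite{FHHHZ}). Corrupt jurors can eliminate a candidate, but they can barely help it survive. So the list of winners has high min-entropy. Low error condensers were first built in \cite{BCDT}; we give a direct construction because we need its structure.

\paragraph{Bounding the correlation.} The event $\Cond=z$ is a constant depth circuit of quasipolynomial size whose inputs are rectangles. If it had a noticeable correlation with inner product, then random self-reduction and a majority vote would give a cheap randomized $\PP$ protocol. This contradicts \cite{PP}.

For Theorem~\ref{thm:sqrt} we argue differently. Only a few candidates survive the honest jurors, and the set of those candidates is described by low degree polynomials \cite{Bra}. What remains is a product of a few ORs of corrupt vetoes. There are about $n$ corrupt players, so these ORs have approximate degree about $\sqrt n$ \cite{NS}. This is the square root saving familiar from quantum protocols for disjointness \cite{BCW}. The event is therefore close to a combination of $2^{n^{1/2+\delta}}$ product functions, and the discrepancy of inner product finishes the proof.

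\subsection{Organization of the Paper}
Section~\ref{sec:prelim} collects notation and known results. Section~\ref{sec:cond} builds the condenser, and Section~\ref{sec:cor} proves the two correlation bounds. Sections~\ref{sec:ext} and~\ref{sec:nm} give the extractor and the non-malleable extractor. Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, $\Delta$ denotes statistical distance, and $\ip uv$ is the inner product over $\F_2$. A prime marks a quantity computed from tampered inputs.

\subsection{Probability Distributions}

\begin{definition}
Given a source $X$ and a map $\alpha$ into $\zo^L$, a point $x$ is \emph{light} for $\alpha$ if $\Pr[\alpha(X)=\alpha(x)]\le2^{1-L}$.
\end{definition}

A value of probability $p>2^{1-L}$ satisfies $p<2(p-2^{-L})$. Summing over such values,
\begin{equation}\label{eq:light}
\Pr[X\text{ is not light for }\alpha]\le2\Delta(\alpha(X),U_L).
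\end{equation}
We use the standard fact \cite{MW} that conditioning on a variable with $2^a$ values lowers min-entropy by at most $a+\log(1/\xi)$, except with probability $\xi$. We also use the following form of the XOR lemma.

\begin{lemma}\label{lem:xor}
Let $W\in\zo^m$ and $W'\in\zo^{m'}$ be random variables and let $G$ be an event. Suppose that $|\E[\one_G(-1)^{\ip\chi W+\ip{\chi'}{W'}}]|\le\xi$ for all $\chi\ne0$ and all $\chi'$. Then $(W,W')$ is within distance $\Pr[\overline G]+2^{(m+m')/2}\xi$ of $(U_m,W')$.
\end{lemma}
\begin{proof}
Let $\nu(w,w')=\Pr[G,W=w,W'=w']$, and let $\bar\nu$ be the average of $\nu$ over $w$. All character sums of $\nu-\bar\nu$ are at most $\xi$ in absolute value. By Parseval $\|\nu-\bar\nu\|_2\le\xi$, so $\|\nu-\bar\nu\|_1\le2^{(m+m')/2}\xi$. The complement of $G$ contributes at most its probability.
\end{proof}

\subsection{Extractors}

A function $\Ext:\zo^n\times\zo^d\to\zo^m$ is a \emph{$(k,\eps)$ extractor} if $\Ext(X,U_d)\approx_\eps U_m$ for every $(n,k)$ source $X$. It is \emph{strong} if this holds jointly with the seed. It is \emph{$t$-non-malleable} if this holds jointly with the seed $\sigma$ and the outputs $\Ext(X,\mathcal A_1(\sigma)),\dots,\Ext(X,\mathcal A_t(\sigma))$, for all maps $\mathcal A_1,\dots,\mathcal A_t$ without fixed points.

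For $u,v\in\zo^L$, let $\IP_\ell(u,v)$ be the first $\ell$ bits of the product $uv$ in $\F_{2^L}$. For every $\chi\neq0$ there is an invertible linear map $T_\chi$ with
\begin{equation}\label{eq:ip}
\ip\chi{\IP_\ell(u,v)}=\ip u{T_\chi v}.
\end{equation}

\subsection{Rectangles and Randomized $\PP$ Protocols}

A \emph{rectangle} is the indicator function of a product set $A\times B$. A matrix has \emph{length} at most $T$ if it is a sum of at most $T$ rectangles with coefficients $\pm1$. Length is subadditive, and submultiplicative under entrywise products.

Circuits have unbounded fan-in AND and OR gates. Negations do not count towards depth, and size counts gates and inputs. A \emph{rectangle circuit} is a circuit whose inputs are rectangles.

A \emph{$\PP$ protocol} is a private coin protocol whose value on an input is its more likely output. Its cost is its communication plus the logarithm of the inverse of its smallest bias. A \emph{randomized $\PP$ protocol} for a function is a distribution over $\PP$ protocols whose value is correct with probability at least $2/3$ on each input. Its cost is the largest cost in its support.

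A matrix $P$ of length $T$ gives a $\PP$ protocol of cost $O(\log(2T))$ for the sign of $2P+1$. The parties pick a random term of $2P+1$. They output its sign if the input lies in its rectangle, and a random bit otherwise.

\subsection{Prerequisites from Previous Work}

\begin{theorem}[\cite{PP}]\label{thm:pp}
There is a constant $c_0>0$ such that, for all large $L$, every randomized $\PP$ protocol for the inner product of two $L$-bit strings has cost at least $L^{c_0}$.
\end{theorem}

The exponent reported in \cite{PP} is $1/4$. Any positive exponent is enough for us.

\begin{theorem}[\cite{GUV}]\label{thm:guv}
Let $k\le n$ and $\eps>0$.
\begin{enumerate}
\item For every constant $\gamma>0$ there is an explicit $(k,\eps)$ extractor with output length at least $(1-\gamma)k$ and seed length $\log n+O(\log(k/\eps))$.
\item If $k$ is at least a large constant times $\log(n/\eps)$, there is an explicit strong $(k,\eps)$ extractor with output length at least $k/2$ and seed length $O(\log(n/\eps))$.
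\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{RRV}]\label{thm:rrv}
For all $k\le n$ and $\eps>0$ there is an explicit strong $(k,\eps)$ extractor with output length $k-2\log(1/\eps)-O(1)$ and seed length $O(\log^4(n/\eps))$.
\end{theorem}

\begin{theorem}[\cite{Li23}]\label{thm:snm}
For all $n,t,m$ and $0<\eta<1/2$ there is an explicit $t$-non-malleable extractor with error $\eta$, output length $m$ and a seed length $d$ with $\log(1/\eta)\le d\le O(t^3\log(nt/\eta))$, for min-entropy $O(d+tm)$.
\end{theorem}

\begin{theorem}[\cite{Li23}]\label{thm:acb}
If $d$ is at least a large constant times $a+\log(1/\eta)$, there is an explicit function $\acb:\zo^d\times\zo^d\times\zo^a\to\zo^{m}$ with $m=\Omega(d)$ and the following property. Let $(V_1,V_1')$ and $(V_2,V_2')$ be independent pairs of $d$-bit variables, where $V_1$ and $V_2$ have min-entropy at least $0.9d$. Then for all $a$-bit strings $\theta\ne\theta'$,
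\[(\acb(V_1,V_2,\theta),\acb(V_1',V_2',\theta'),V_2,V_2')\approx_\eta(U_m,\acb(V_1',V_2',\theta'),V_2,V_2').\]
\end{theorem}

We state Braverman's theorem in its sandwiching form, which is equivalent to the usual one by \cite{Baz}.

\begin{theorem}[\cite{Bra}]\label{thm:bra}
For every depth $3$ circuit $f$ of size $S$ and every $0<\rho<1/2$, there are real polynomials $f^-\le f\le f^+$ on the Boolean cube, of degree $\log^{O(1)}(S/\rho)$, with $\E[f^+-f^-]\le\rho$ under the uniform distribution.
\end{theorem}

\begin{theorem}[\cite{NS}, with standard amplification]\label{thm:ns}
For $0<\xi<1/2$, the OR of $q$ bits is within $\xi$, at every Boolean point, of a real polynomial of degree $O(\sqrt q\log(1/\xi))$.
\end{theorem}

\section{Two Source Condenser}\label{sec:cond}

Fix a constant $0<\delta\le1$. From now on $n$ is large and $\ell\ge\log n$ is an integer. We write $\poly(\ell)$ for $\ell^{O(1)}$, where hidden constants depend only on $\delta$. Our entropy requirements dominate all the $\poly(\ell)$ quantities below, and statements about min-entropy above $n$ are vacuous. So we may assume that these quantities are at most $n$.

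\subsection{The Condenser Construction}

Let $K$ be a large absolute constant, and put
\[b=\lceil K\log n\rceil,\qquad M=2^b,\qquad s=\ell b=O(\ell^2),\qquad\rho=2^{-\ell^4}.\]
Let $D$ be the largest integer with $(1-1/M)^D\ge8\ell/M$. Then $D\le M\ln M$ and
\begin{equation}\label{eq:surv}
8\ell/M\le(1-1/M)^D\le16\ell/M.
\end{equation}
A \emph{candidate} is a pair $(i,c)\in[\ell]\times\zo^b$, and we say that it runs in election $i$. Its \emph{jurors} are the \emph{players} $(i,c,j)$ with $j\in[D]$. There are at most $M^3$ players, so we name them by $3b$-bit strings.

\begin{algo}[$\Cond(x,y)$]\label{alg:cond}\ \\
\textbf{Input:} $x,y\in\zo^n$. \quad\textbf{Output:} an element of $\zo^s\cup\{\bot\}$.\\
\textbf{Sub-Routines and Parameters:}
\begin{itemize}
\item Let $t=\poly(\ell)$ be the degree in Theorem~\ref{thm:bra} for size $M^5$ and error $\rho$.
\item Let $J=b^{O(1)}$ be a power of two, large enough for $\Gamma$ below. Put $\tau=3b+\log J\le4b$.
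\item Let $\snm:\zo^n\times\zo^d\to\zo^b$ be the $Jt$-non-malleable extractor of Theorem~\ref{thm:snm} with error $\eta=(\rho M^{-5t})^2$. Here $\tau<d=\poly(\ell)$.
\item Let $\Samp:\zo^n\times[N]\to\zo^{d-\tau}$ be a $(2d,1/8)$ extractor from Theorem~\ref{thm:guv}(1). Here $N\le n\cdot\poly(\ell)$ is a power of two.
\item Let $q=2^{\lceil(1+\delta)\log N\rceil}$, and let $\Gamma:\zo^{3b}\times[J]\to[N]$ be a $(\log q,1/4)$ extractor from Theorem~\ref{thm:guv}(1).
\end{itemize}
\begin{enumerate}
\item For each player $p$ and each $e\in[J]$, form the seed $\sigma_{p,e}(y)=\Samp(y,\Gamma(p,e))\circ p\circ e$.
\item Compute $R_p=\bigoplus_{e\in[J]}\snm(x,\sigma_{p,e}(y))$. Player $p$ \emph{vetoes} if $R_p=0^b$.
\item A candidate \emph{survives} if none of its jurors vetoes. If some election has no survivor, output $\bot$.
\item Otherwise output $z_1\circ\dots\circ z_\ell$, where $z_i$ is the lexicographically first $c$ such that $(i,c)$ survives.
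\end{enumerate}
\end{algo}

These choices are not circular. Since $2d\le n$, we have $N\le n^{O(1)}$ with an absolute exponent. Hence $q\le M/2$ once $K$ is a large absolute constant. The seed length of $\Gamma$ is then $O(\log b)$ whatever $N$ is, so $J$ can be fixed in advance. The algorithm runs in time $\poly(n)$.

\subsection{Analysis of the Condenser}

Let $k_1=\poly(\ell)$ be the larger of $2d+\ell^4$ and the entropy requirement of $\snm$.

\begin{lemma}\label{lem:honest}
Let $X,Y$ be independent $(n,k_1)$ sources. There is a set of \emph{good} strings $y$, containing $Y$ with probability at least $1-\rho$, with the following property. For each good $y$ we can declare fewer than $q$ players \emph{corrupt} and the rest \emph{honest} so that, if $\omega$ is the concatenation of the honest strings $R_p(X,y)$ and $f$ is any depth $3$ circuit of size at most $M^5$, then:
\begin{enumerate}
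\item $|\E f(\omega)-\E f(U)|\le2\rho$, where $U$ is uniform;
\item $\E|f^+(\omega)-f(\omega)|\le3\rho$ for some $f^+$ that is a combination of at most $M^{4t}$ characters, each on at most $t$ bits, with coefficients in $[-2,2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first step is the argument of \cite{CZ}. Call a seed $\sigma$ \emph{safe} if, for every choice of $Jt$ seeds different from $\sigma$, the output $\snm(X,\sigma)$ is $\sqrt\eta$-close to uniform jointly with the outputs on those seeds. Let the tampering maps send each $\sigma$ to its worst choice. Markov's inequality shows that at most a $\sqrt\eta$ fraction of the seeds are unsafe.

Let $\mathcal B\subseteq\zo^{d-\tau}$ be the set of prefixes of unsafe seeds. Its density is at most $2^\tau\sqrt\eta\le1/8$. Call $y$ good if $\Samp(y,v)\in\mathcal B$ for at most $N/4$ indices $v$. Fewer than $2^{2d}$ strings are not good, since otherwise the uniform distribution on them would contradict the guarantee of $\Samp$. So $Y$ is good except with probability $2^{2d-k_1}\le\rho$.

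Fix a good $y$. Call $p$ corrupt if $\Samp(y,\Gamma(p,e))\in\mathcal B$ for every $e\in[J]$. On corrupt players, $\Gamma$ takes values in a set of density at most $1/4$. By the guarantee of $\Gamma$ there are fewer than $q$ of them.

Consider a parity of between $1$ and $t$ bits of $\omega$. It involves at most $Jt$ seeds, which are distinct because of their suffixes. It also involves an honest player, and one of that player's seeds is safe. So its expectation, as a $\pm1$ character, is at most $2\sqrt\eta$ in absolute value.

Take $f^\pm$ from Theorem~\ref{thm:bra}. Since $\E|f^\pm(U)|\le1+\rho$, their Fourier coefficients lie in $[-2,2]$. As $\omega$ has fewer than $M^4$ bits, each has at most $M^{4t}$ nonzero coefficients. Hence
\[|\E f^\pm(\omega)-\E f^\pm(U)|\le4M^{4t}\sqrt\eta\le\rho.\]
Both claims now follow from $f^-\le f\le f^+$.
\end{proof}

For a good $y$, say that a candidate \emph{qualifies} if none of its honest jurors vetoes. Every survivor qualifies. If the honest strings were uniform, candidates would qualify independently, each with probability at most $(1-1/M)^{D-q}\le32\ell/M$. Here we used \eqref{eq:surv} and $q\le M/2$. So by Lemma~\ref{lem:honest}(1), for every set $\mathcal S$ of candidates,
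\begin{equation}\label{eq:qual}
\Pr_X[\text{all candidates in $\mathcal S$ qualify}]\le(32\ell/M)^{|\mathcal S|}+2\rho.
\end{equation}

\begin{lemma}\label{lem:cond}
Let $X,Y$ be independent $(n,k_1)$ sources and $Z=\Cond(X,Y)$. Then $\Pr[Z=\bot]\le2^{-4\ell}$, and $\Pr[Z=z]\le2(32\ell)^\ell2^{-s}$ for every $z\in\zo^s$.
\end{lemma}

\begin{proof}
Fix a good $y$. Each election has at least $M/2$ candidates whose jurors are all honest. For uniform strings, \eqref{eq:surv} shows that none of these survives with probability at most $(1-8\ell/M)^{M/2}\le\exp(-4\ell)$. This event is a depth $3$ circuit in the honest bits. Therefore
\[\Pr[Z=\bot]\le\ell(\exp(-4\ell)+2\rho)+\rho\le2^{-4\ell}.\]
If $Z=z$, then all $\ell$ candidates $(i,z_i)$ qualify. By \eqref{eq:qual} we get $\Pr[Z=z]\le(32\ell)^\ell2^{-s}+3\rho$, and $3\rho\le2^{-s}$.
\end{proof}

As a result, $Z$ avoids any sparse set that is determined by one of the two sources.

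\begin{lemma}\label{lem:avoid}
Let $X,Y$ be independent $(n,k_1+2s)$ sources and $Z=\Cond(X,Y)$. If the sets $T_x\subseteq\zo^s$ satisfy $\E|T_X|\le n^{-2\ell}2^s$, then $\Pr[Z\in T_X]\le2^{-4\ell}$. The same holds for sets determined by $Y$.
\end{lemma}

\begin{proof}
Put $\pi_z=\Pr[z\in T_X]$, so that $\Pr[Z\in T_X]=\sum_z\pi_z\Pr[Z=z\mid z\in T_X]$. The terms with $\pi_z<2^{-2s}$ add up to at most $2^{-s}$. In every other term, $X$ conditioned on $z\in T_X$ is an $(n,k_1)$ source independent of $Y$. By Lemma~\ref{lem:cond} these terms add up to at most
\[2(32\ell)^\ell2^{-s}\sum_z\pi_z\le2(32\ell/n^2)^\ell.\]
Since $\ell\le n$ and $n$ is large, the total is at most $2^{-4\ell}$. The proof for $Y$ is the same.
\end{proof}

Write $F_z(x,y)=\one[\Cond(x,y)=z]$.

\begin{lemma}\label{lem:circuit}
For every $z\in\zo^s\cup\{\bot\}$, $F_z$ has a rectangle circuit of depth $4$ and size $2^{\poly(\ell)}$.
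\end{lemma}

\begin{proof}
Prescribing the $J$ seeds of a player is a condition on $y$. Once they are prescribed, its veto is a condition on $x$. So each veto is an OR of at most $2^{Jd}$ rectangles. By Steps 3 and 4 of Algorithm~\ref{alg:cond}, $F_z$ is a depth $3$ circuit of polynomial size in the vetoes.
\end{proof}

\section{Correlation with Inner Product}\label{sec:cor}

Let $X,Y$ be independent sources on $n$ bits, and let $\alpha,\beta:\zo^n\to\zo^L$. Let $A$ be the set of points light for $\alpha$ with respect to $X$, and $B$ the set of points light for $\beta$ with respect to $Y$. For a real matrix $F$ define
\[\cor(F)=\Big|\E\big[\one_A(X)\one_B(Y)F(X,Y)(-1)^{\ip{\alpha(X)}{\beta(Y)}}\big]\Big|.\]
We bound $\cor(F_z)$ in two ways.

\subsection{A Bound from Randomized $\PP$ Protocols}

We begin with the standard probabilistic polynomials \cite{BRS,Tar}, applied to rectangles.

\begin{lemma}\label{lem:prob}
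Let $F$ have a rectangle circuit of constant depth $h$ and size $S\ge2$, and let $0<\xi\le1/2$. There is a random matrix $P$, always of length at most $2^{\log^{O(h)}(S/\xi)}$, with $\Pr[P(x,y)=F(x,y)]\ge1-\xi$ for all $x,y$.
\end{lemma}

\begin{proof}
Consider an OR gate whose inputs are represented by matrices $P_j$ of length at most $T$. For each rate $2^{-a}$ with $0\le a\le\lceil\log S\rceil+1$, sample $O(\log(S/\xi))$ random subsets of the inputs at that rate. If some input is $1$, then except with probability $\xi/S$ one of these subsets contains exactly one such input. Represent the gate by
\[1-\prod_I\Big(1-\sum_{j\in I}P_j\Big),\]
where $I$ ranges over the sampled subsets. This matrix has length $(2ST)^{O(\log^2(S/\xi))}$. Represent negation by $1-P$, and AND by De Morgan's law. Induction on depth bounds the length, and a union bound over gates bounds the error.
\end{proof}

\begin{lemma}\label{lem:corpp}
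For each $h$ there is a constant $C_h$ with the following property. Let $F$ have a rectangle circuit of depth $h$ and size $S\ge2$, let $0<\xi\le1/2$, and let $L\ge\log^{C_h}(S/\xi)$. Then $\cor(F)\le\xi$ for all $X,Y,\alpha,\beta$.
\end{lemma}

\begin{proof}
Suppose that $\cor(F)>\xi$. We first pass to uniform inputs. Choose a random map $\phi:\zo^L\to\zo^n\cup\{*\}$ with
\[\Pr[\phi(u)=x]=2^{L-1}\Pr[X=x]\cdot\one[x\in A,\ \alpha(x)=u].\]
By lightness these probabilities sum to at most $1$ for each $u$, and the remaining mass goes to $*$. Choose $\psi$ independently, in the same way, from $Y$, $B$ and $\beta$. Let $F^*(u,v)=F(\phi(u),\psi(v))$, with value $0$ if either argument is $*$. For uniform $u,v$ put
\[\mu=\E_{u,v}[F^*(u,v)(-1)^{\ip uv}].\]
The average of $\mu$ over $\phi,\psi$ has absolute value $\cor(F)/4$. So we can fix $\phi,\psi$ with $|\mu|>\xi/4$. Preimages of rectangles are rectangles, so $F^*$ has a rectangle circuit of depth $h+1$ and size $S+2$.

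Next we use random self-reduction. For uniform $a,a'\in\zo^L$ let
\[Q(u,v)=\mathrm{sign}(\mu)\,(-1)^{\ip u{a'}+\ip av+\ip a{a'}}\,F^*(u+a,v+a').\]
Then $|Q|\le1$, and $\E[(-1)^{\ip uv}Q(u,v)]=|\mu|$ for \emph{every} $u,v$. Add up $m=\lceil96/\xi^2\rceil$ independent copies of $Q$. By Chebyshev's inequality, at each entry the sum is nonzero with sign $(-1)^{\ip uv}$, except with probability $1/(m\mu^2)\le1/6$.

In each copy, replace $F^*$ by the matrix of Lemma~\ref{lem:prob} with error $1/(6m)$. This changes a given entry of the sum with probability at most $1/6$. The sign factor in $Q$ has length at most $4$. So the new sum has length $2^{\log^{O(h)}(S/\xi)}$, and at each entry it has the correct sign with probability at least $2/3$. It gives a randomized $\PP$ protocol for inner product of cost $\log^{O(h)}(S/\xi)$. For large $C_h$ this contradicts Theorem~\ref{thm:pp}.
\end{proof}

This is the only place where we use Theorem~\ref{thm:pp}.

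\subsection{A Bound from Approximate Degree}

\begin{lemma}\label{lem:cordeg}
There is $L_0=\sqrt q\cdot\poly(\ell)$ such that the following holds for $L\ge L_0$. If $X,Y$ are independent $(n,k_1)$ sources, then $\cor(F_z)\le2^{-10s}$ for all $z\in\zo^s$ and all $\alpha,\beta$.
\end{lemma}

\begin{proof}
Put $\xi=2^{-11s}$ and $r=200\ell^2+11s=O(\ell^2)$. There are at most $M^{2r}$ sets of at most $r$ candidates. Also $M^{2r}\rho=2^{O(\ell^3)-\ell^4}\le\xi$.

\emph{Step 1: approximating $F_z$.} Fix a good $y$. For a set $\mathcal S$ of candidates, let $f_{\mathcal S}$ indicate that $\mathcal S$ is exactly the set of qualifying candidates. This is a depth $3$ circuit of size at most $M^5$ in the honest bits. When $f_{\mathcal S}=1$, a candidate survives if and only if it lies in $\mathcal S$ and none of its corrupt jurors vetoes. Hence
\[F_z=\sum_{\mathcal S}f_{\mathcal S}\,g_{\mathcal S},\]
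where $g_{\mathcal S}$ is either $0$ or a product of at most $|\mathcal S|$ factors. Each factor is an OR of fewer than $q$ corrupt vetoes, or the negation of one.

Suppose that $|\mathcal S|\le r$. Approximate each factor to within $\xi/(2r)$ by Theorem~\ref{thm:ns}, and multiply. This gives a polynomial $\tilde g_{\mathcal S}$ in the corrupt vetoes, of degree at most $\Lambda=\sqrt q\cdot\poly(\ell)$, with $|\tilde g_{\mathcal S}-g_{\mathcal S}|\le\xi$ at every Boolean point. In particular $|\tilde g_{\mathcal S}|\le2$. So it is a combination of at most $M^\Lambda$ characters with coefficients in $[-2,2]$.

With $f^+_{\mathcal S}$ from Lemma~\ref{lem:honest}(2), define
\[P(\cdot,y)=\sum_{|\mathcal S|\le r}f^+_{\mathcal S}\,\tilde g_{\mathcal S}.\]
By \eqref{eq:qual}, the probability that at least $r$ candidates qualify is at most
\[\binom{\ell M}{r}\big((32\ell/M)^r+2\rho\big)\le(96\ell^2/r)^r+2\xi\le3\xi.\]
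Therefore
\begin{align*}
\E_X|F_z-P|&\le3\xi+\sum_{|\mathcal S|\le r}\E_X\big[f_{\mathcal S}|g_{\mathcal S}-\tilde g_{\mathcal S}|\big]+\sum_{|\mathcal S|\le r}2\,\E_X|f^+_{\mathcal S}-f_{\mathcal S}|\\
&\le3\xi+\xi+6\rho M^{2r}\le10\xi.
\end{align*}
Set $P(\cdot,y)=0$ when $y$ is not good. Then $\E_{X,Y}|F_z-P|\le11\xi$.

\emph{Step 2: separating the variables.} For a $J$-tuple of seeds, consider the string $\bigoplus_e\snm(x,\sigma_e)$. Its $b$ bits, and the bit indicating that it is zero, give $b+1$ functions of $x$ with values $\pm1$. Let $\Phi$ be the family of all products of at most $t+\Lambda$ such functions, over all tuples of seeds. This family does not depend on $y$, and $\log|\Phi|\le\sqrt q\cdot\poly(\ell)$. Expanding $P$ into characters gives
\[P(x,y)=\sum_{\varphi\in\Phi}\varphi(x)\,\kappa_\varphi(y),\qquad|\kappa_\varphi(y)|\le\kappa:=4M^{2r+4t+\Lambda}.\]

\emph{Step 3: discrepancy.} Fix $\varphi$. The vector $u\mapsto\E[\one_A(X)\varphi(X)\one[\alpha(X)=u]]$ has $\ell_1$ norm at most $1$ and entries at most $2^{1-L}$ in absolute value. So its squared $\ell_2$ norm is at most $2^{1-L}$. The same holds for the vector defined by $Y$, $B$, $\beta$ and $\kappa_\varphi/\kappa$. The matrix $((-1)^{\ip uv})$ has operator norm $2^{L/2}$. Hence
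\[\cor(P)\le|\Phi|\,\kappa\,2^{1-L/2},\]
which is at most $\xi$ for a suitable $L_0=\sqrt q\cdot\poly(\ell)$. Thus $\cor(F_z)\le12\xi\le2^{-10s}$.
\end{proof}

\section{Two Source Extractor}\label{sec:ext}

\subsection{The Extractor Construction}

\begin{algo}[$\TExt_0(x,y)$]\label{alg:ext}\ \\
\textbf{Input:} $x,y\in\zo^n$. \quad\textbf{Output:} a string in $\zo^\ell$.\\
\textbf{Sub-Routines and Parameters:} Let $L\ge s$ be a parameter. Let $\Ext:\zo^n\times\zo^s\to\zo^L$ be a strong $(2L,\frac12n^{-2\ell})$ extractor from Theorem~\ref{thm:guv}(2). It needs $O(\ell\log n)$ seed bits, which is at most $s$ when $K$ is large.
\begin{enumerate}
\item Compute $z=\Cond(x,y)$. If $z=\bot$, replace it by $0^s$.
\item Output $\IP_\ell(\Ext(x,z),\Ext(y,z))$.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:core}
For a suitable $L$, the function $\TExt_0$ is an explicit two source extractor with error $2^{-2\ell}$ for min-entropy $k_0=\poly(\ell)$. Without Theorem~\ref{thm:pp}, the same holds with $k_0=n^{1/2+\delta}\poly(\ell)$.
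\end{lemma}

\begin{proof}
We choose $L$ so that $\cor(F_z)\le2^{-10s}$ for all $z\in\zo^s$, all $\alpha,\beta$, and all independent $(n,k_1)$ sources. By Lemmas~\ref{lem:circuit} and~\ref{lem:corpp}, some $L=\poly(\ell)$ suffices. Alternatively, by Lemma~\ref{lem:cordeg} and the bound $q\le2N^{1+\delta}$, some $L=n^{1/2+\delta}\poly(\ell)$ suffices. Put $k_0=2L+k_1+2s$.

Let $X,Y$ be independent $(n,k_0)$ sources, $Z=\Cond(X,Y)$ and $W=\TExt_0(X,Y)$. Let $T_x$ be the set of $z$ such that $x$ is not light for $\Ext(\cdot,z)$. By \eqref{eq:light} and the strongness of $\Ext$, we have $\E|T_X|\le n^{-2\ell}2^s$. The same holds for $Y$.

Let $G$ be the event that $Z\ne\bot$ and that both $X$ and $Y$ are light for $\Ext(\cdot,Z)$. By Lemmas~\ref{lem:cond} and~\ref{lem:avoid}, $\Pr[\overline G]\le3\cdot2^{-4\ell}$.

Fix $\chi\ne0$, and split $\E[\one_G(-1)^{\ip\chi W}]$ according to the value $z$ of $Z$. By \eqref{eq:ip}, the term for $z$ has absolute value $\cor(F_z)$, with $\alpha=\Ext(\cdot,z)$ and $\beta=T_\chi\Ext(\cdot,z)$. Here we use that the invertible map $T_\chi$ does not change which points are light. So the sum is at most $2^s2^{-10s}$ in absolute value. By Lemma~\ref{lem:xor}, the error is at most $3\cdot2^{-4\ell}+2^{\ell/2-9s}\le2^{-2\ell}$.
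\end{proof}

\subsection{Extracting Almost All the Entropy}

We lengthen the output by the method of Shaltiel \cite{Sha}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sqrt}]
Take $\delta=1$ for Theorem~\ref{thm:main}; for Theorem~\ref{thm:sqrt} we may assume $\delta\le1$. For large $C$, the hypothesis forces $n$ to be large. Let $\ell=\lceil\log^5(n/\eps)\rceil$, and take $\TExt_0$ and $k_0$ from the corresponding part of Lemma~\ref{lem:core}. Put $m=k-k_0-\ell$. Let $E:\zo^n\times\zo^\ell\to\zo^m$ be a strong $(k,\eps/4)$ extractor from Theorem~\ref{thm:rrv}. Define
\[\TExt(x,y)=E(x,w)\circ E(y,w),\qquad\text{where }w=\TExt_0(x,y).\]
For large $C$, the output length $2m$ is as claimed.

Let $W=\TExt_0(X,Y)$, and let $U$ be an independent uniform $\ell$-bit string. We claim that
\begin{equation}\label{eq:boost}
(W,E(X,W),Y)\approx_{3\cdot2^{-\ell}}(U,E(X,U),Y).
\end{equation}
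Call a pair $(w,a)$ \emph{typical} if $\Pr[E(X,w)=a]\ge2^{-m-\ell}$. For a typical pair, let $X_{w,a}$ be $X$ conditioned on $E(X,w)=a$. This is an $(n,k_0)$ source. Let $B_{w,a}$ be the set of $y$ with
\[\Pr[\TExt_0(X_{w,a},y)=w]<2^{-\ell}-2^{-2\ell}.\]
Then $\Pr[Y\in B_{w,a}]<2^{-\ell}$. Otherwise $Y$ conditioned on this set would be an $(n,k_0)$ source, and together with $X_{w,a}$ it would contradict Lemma~\ref{lem:core}.

So under the right side of \eqref{eq:boost}, a triple $(w,a,y)$ has $(w,a)$ typical and $y\notin B_{w,a}$, except with probability $2\cdot2^{-\ell}$. The left side gives each such triple at least $1-2^{-\ell}$ times the probability that the right side gives it. This proves \eqref{eq:boost}.

Since $E$ is strong, $(W,E(X,W),Y)$ is within $\eps/4+3\cdot2^{-\ell}$ of $(U,U_m,Y)$. This gives the claim about the first half of the output, and the second half is symmetric. Finally, apply the map $(w,a,y)\mapsto(a,E(y,w))$. It shows that $\TExt(X,Y)$ is within $\eps/2+3\cdot2^{-\ell}\le\eps$ of $U_{2m}$.
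\end{proof}

\section{Two Source Non-Malleable Extractor}\label{sec:nm}

We insert a correlation breaker between the condenser and the final inner product. Its error will be far below $2^{-s}$. This lets us sum over the outputs of the condenser on both the original and the tampered input. In this section $\delta=1$.

\begin{algo}[$\nmExt(x,y)$]\label{alg:nm}\ \\
\textbf{Input:} $x,y\in\zo^n$. \quad\textbf{Output:} a string in $\zo^\ell$.\\
\textbf{Sub-Routines and Parameters:} Put $\xi=2^{-11s}$.
\begin{itemize}
\item Let $H_z(x)=\sum_{i=1}^nx_iz^{i-1}$, computed in $\F_{2^s}$.
\item Let $L_1\ge110s$ be a large constant times $s$. Let $\Ext_1$ be the extractor of Algorithm~\ref{alg:ext} with output length $L_1$.
\item Let $\acb$ be from Theorem~\ref{thm:acb}, with input length $L_1$, advice length $3s$ and error $\xi$.
\item Let $L=\poly(\ell)$ be large enough for Lemma~\ref{lem:corpp}, with error $\xi$, to apply to the AND of two circuits from Lemma~\ref{lem:circuit}.
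\item Let $\Ext_2$ be a strong $(2L,\xi)$ extractor from Theorem~\ref{thm:guv}(2) with output length $L$. It needs $O(s)$ seed bits, so an output of $\acb$ can serve as its seed.
\end{itemize}
\begin{enumerate}
\item Compute $z=\Cond(x,y)$, reading $\bot$ as $0^s$ below. Put $\theta=z\circ H_z(x)\circ H_z(y)$.
\item Compute $v_1=\Ext_1(x,z)$ and $v_2=\Ext_1(y,z)$.
\item Compute $w_1=\acb(v_2,v_1,\theta)$ and $w_2=\acb(v_1,v_2,\theta)$.
\item Compute $\alpha=\Ext_2(x,w_1)$ and $\beta=\Ext_2(y,w_2)$. Output $\IP_\ell(\alpha,\beta)$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:nm}]
Let $X,Y$ be independent sources with min-entropy $k=k_1+3L+2L_1+21s=\poly(\ell)$. Let $O$ and $O'$ be the outputs on $(X,Y)$ and on $(f(X),g(Y))$. Let $G$ be the event that $Z=\Cond(X,Y)\ne\bot$, that $X$ and $Y$ are light for $\Ext_1(\cdot,Z)$, and that $\theta\ne\theta'$.

Suppose that $f$ has no fixed point; the case of $g$ is the same. If $Z\neq\bot$ and $\theta=\theta'$, then $H_Z(X)=H_Z(f(X))$. For each $x$, at most $n\le n^{-2\ell}2^s$ values of $z$ satisfy $H_z(x)=H_z(f(x))$. So Lemmas~\ref{lem:cond} and~\ref{lem:avoid} give $\Pr[\overline G]\le4\cdot2^{-4\ell}$.

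Fix $\chi\ne0$ and $\chi'$. Split
\begin{equation}\label{eq:nm}
\E\big[\one_G(-1)^{\ip\chi O+\ip{\chi'}{O'}}\big]
\end{equation}
according to the two condenser outputs $z\in\zo^s$ and $z'\in\zo^s\cup\{\bot\}$, and the four hash values in $\theta\ne\theta'$. There are at most $2^{6s+1}$ terms. We show that each is at most $2^{-10s}$ in absolute value.

\emph{Restricting to a rectangle.} Fix one term. With $z,z'$ fixed, the conditions on lightness and on hash values define a rectangle $\mathcal R$. The only other condition is
\[F(x,y):=F_z(x,y)\,F_{z'}(f(x),g(y))=1,\]
and Lemma~\ref{lem:corpp} applies to $F$. We may assume that $\mathcal R$ has probability at least $2^{-10s}$.

Condition $(X,Y)$ on $\mathcal R$, but not on $F=1$. The sources stay independent and have min-entropy at least $k-10s$. Define all later variables by running Steps 2--4 with the fixed values $z,z',\theta,\theta'$. On the event $F=1$ they agree with the true execution. By lightness, $V_1$ and $V_2$ have min-entropy at least $L_1-1-10s\ge0.9L_1$.

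\emph{Fixing the tampered output.} Let $\Pi=(V_1,V_1',V_2,V_2',\alpha',\beta')$. We claim that
\begin{equation}\label{eq:unif}
(\alpha,\Pi)\approx_{3\xi}(U_L,\Pi)\qquad\text{and}\qquad(\beta,\Pi)\approx_{3\xi}(U_L,\Pi).
\end{equation}
By symmetry it is enough to treat $\beta$. By Theorem~\ref{thm:acb}, $W_2$ is $\xi$-close to uniform jointly with $(W_2',V_2,V_2')$. Fix $(V_2,V_2')$, which is a function of $Y$. Then fix $W_2'$, which is now a function of $X$. Then fix $\beta'$, which is now a function of $Y$.

After these fixings $X$ and $Y$ are still independent. The seed $W_2$ is a function of $X$ and is on average $\xi$-close to uniform. Except with probability $\xi$, the source $Y$ has min-entropy at least $k-21s-2L_1-L\ge2L$. Since $\Ext_2$ is strong, $\beta$ is $3\xi$-close to uniform jointly with $W_2$ and the fixed variables. Given $W_2$ as well, $\beta$ is a function of $Y$, so we may also reveal $X$. As $\Pi$ is determined by $X$ and the fixed variables, \eqref{eq:unif} follows.

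\emph{Applying the correlation bound.} Fix $\Pi$. Its first four entries determine $W_1,W_1',W_2,W_2'$. Then $\alpha,\alpha'$ are functions of $X$, and $\beta,\beta'$ are functions of $Y$. So $X$ and $Y$ remain independent, and $O'=\IP_\ell(\alpha',\beta')$ is constant.

Apply Lemma~\ref{lem:corpp} to these conditioned sources, with the maps $\alpha$ and $T_\chi\beta$. The pairs of light points contribute at most $\xi$. By \eqref{eq:light} and \eqref{eq:unif}, the other pairs have probability at most $12\xi$ on average over $\Pi$. So the term is at most $13\xi\le2^{-10s}$.

Thus \eqref{eq:nm} is at most $2^{1-4s}$ in absolute value. By Lemma~\ref{lem:xor}, $(O,O')$ is within $4\cdot2^{-4\ell}+2^{\ell+1-4s}\le2^{-\ell}$ of $(U_\ell,O')$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conc}

A two source condenser can supply the seed for its own sources, provided that inner product is hard on average for the computation that produces the seed. With the lower bound of \cite{PP}, this gives extractors with any error $\eps$ for min-entropy $\log^{O(1)}(n/\eps)$. With approximate degree alone, it gives exponentially small error for min-entropy $n^{1/2+\delta}$.

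The main question left is to reach $k=O(\log(n/\eps))$. Our exponent $C$ is large and we have not optimized it, but the method cannot give $C=1$ as it stands: the final inner product is polynomially longer than the seed. It would also be interesting to extend Theorem~\ref{thm:main} to sumset sources, which would cover the affine, interleaved and small space sources treated in \cite{Li23}.

\end{document}
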